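# W\*-SUPERRIGIDITY FOR AFFINE GROUPS WITH PROPERTY (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\geq 3$, let $\Gamma$ be a finite index subgroup of $\mathrm{SL}_n(\mathbb Z)$ and put $E=\mathbb Z^n\rtimes\Gamma$. We prove Connes' rigidity conjecture for $E$ in its strong form: if $\Lambda$ is any countable group and $L\Lambda$ is isomorphic to an amplification $(LE)^t$, then $t=1$ and the isomorphism comes from an isomorphism of groups. For $\mathbb Z^d\rtimes\Gamma$, with $\Gamma$ a non-uniform arithmetic lattice in a simple Lie group of higher rank, we show that the group factor determines the group up to commensurability. In this generality commensurability cannot be improved to isomorphism.

## §0. Introduction.

Property (T) often forces a measurable object to be algebraic. A. Ioana proved in [I] that a measurable cocycle, with countable target, for an ergodic profinite action of a property (T) group is cohomologous to a locally constant one. He deduced that such actions are orbit equivalence superrigid, applied this to $\mathrm{SL}_n(\mathbb Z)$ and $\mathbb Z^n\rtimes \mathrm{SL}_n(\mathbb Z)$, and pointed to superrigidity at the level of von Neumann algebras as the next goal. The model problem at that level is A. Connes' conjecture that an ICC property (T) group $E$ is determined by its von Neumann algebra $LE$ ([C]).

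We solve this problem for $\mathbb Z^n\rtimes \mathrm{SL}_n(\mathbb Z)$. Recall that a group is *ICC* if its non-trivial conjugacy classes are infinite. We write $M^t$ for the amplification of a II$_1$ factor $M$, and $u_g\in LE$, $v_s\in L\Lambda$ for the canonical unitaries.

**Theorem A (W\*-superrigidity).** *Let $n\geq3$, let $\Gamma\subset\mathrm{SL}_n(\mathbb Z)$ have finite index and put $E=\mathbb Z^n\rtimes\Gamma$. Let $\Lambda$ be any countable group and $\theta:(LE)^t\to L\Lambda$ an isomorphism. Then $t=1$, and there are a group isomorphism $\delta:E\to\Lambda$, a character $\eta:E\to\mathbb T$ and a unitary $w\in L\Lambda$ such that $\theta(u_g)=\eta(g)\,wv_{\delta(g)}w^*$ for all $g\in E$.*

Let us place this among earlier results. The form of the conjecture used here is due to S. Popa ([P3]). The first W\*-superrigid groups were found by Ioana, Popa and S. Vaes ([IPV]), and the first with property (T) by I. Chifan, Ioana, D. Osin and B. Sun ([CIOS]). In 2026, OpenAI ([O1]) and S. Zhou ([Zh]) showed that the conjecture fails in general. On the other hand, [O2] proves rigidity for property (T) lattices in semisimple groups over local fields of characteristic zero. The groups of Theorem A are the basic arithmetic property (T) groups outside that class. Our proof does not use [O2].

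For other affine groups we obtain rigidity up to finite index.

**Theorem B (Virtual superrigidity).** *Let $\mathbf G\subset\mathrm{SL}_d$ be an algebraic $\mathbb Q$-group such that $G=\mathbf G(\mathbb R)^0$ is a simple Lie group of real rank at least $2$ fixing no non-zero vector of $\mathbb R^d$. Let $\Gamma$ be a finite index subgroup of $G\cap\mathrm{SL}_d(\mathbb Z)$, assume that $G/\Gamma$ is not compact, and put $E=\mathbb Z^d\rtimes\Gamma$. If $L\Lambda\cong(LE)^t$ for a countable group $\Lambda$ and some $t>0$, then $\Lambda$ and $E$ have isomorphic finite index subgroups.*

This is optimal already for $\Gamma=\mathrm{Sp}_4(\mathbb Z)$ (Example 6.2).

As in [PV1] and [IPV], we study the comultiplication $v_s\mapsto v_s\otimes v_s$. The main difficulty is to locate the image of $L\mathbb Z^d$. The results of [OP] and [PV3] on normalizers require weak amenability, which fails in higher rank ([LS]), and those of [BIP] require weak compactness, which fails for $L\mathbb Z^d\subset LE$. The next theorem replaces them. Here $\prec$ is Popa's intertwining relation ([P2]).

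**Theorem C (Intertwining).** *Let $E=\mathbb Z^d\rtimes\Gamma$ be as in Theorem B. Let $\tilde M=N\rtimes\Gamma$ be any tracial crossed product and $\pi:E\to\mathcal U(\tilde M)$ a homomorphism. Assume that*

$(*)$ *the algebra of operators on $L^2\tilde M$ commuting with the left action of $N$ and the right action of $\pi(E)$ has a faithful normal state invariant under conjugation by the left action of $\Gamma$.*

*Then $\pi(\mathbb Z^d)''\prec N$.*

We sketch the proof. From $(*)$ and the action of $\Gamma$ on the flag variety we deduce that $\pi(\mathbb Z^d)$ has polynomial growth over $N$: its part of Fourier length $r$ lies close to an $N$-module of dimension $r^{O(1)}$. Now conjugate an element of $\pi(\mathbb Z^d)$ by a long random word in $\pi(\Gamma)$. The part of length $r$ carries only $O(\log r)$ bits of information, so it barely depends on a typical letter among the first $(\log r)^4$. If $\pi(\mathbb Z^d)''\nprec N$, this produces a $\Gamma$-invariant measure on the compactified symmetric space, which is impossible.

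For this argument, conjugation by such words must hardly change lengths, although a priori $\pi$ has no regularity at all. We obtain the regularity from property (T), in the spirit of [I]. The same regularity criterion is used a second time, to analyze cocycles over the torus.

Section 1 proves the growth estimate and Section 2 the regularity criterion. Theorem C is proved in Section 3. Section 4 treats toral cocycles, Section 5 proves Theorems A and B, and Section 6 contains an application and an example.

## §1. Boundary realizations.

*Conventions.* Throughout, $G,\Gamma,E$ are as in Theorem B and $V=\mathbb Z^d$. Theorem A is the case $G=\mathrm{SL}_d(\mathbb R)$. The group $E$ is ICC and has property (T) ([BHV]). The letters $C,c$ denote positive constants which may change from line to line.

Let $\mathsf K\subset G$ be a maximal compact subgroup, $\mathsf A$ a maximal split torus of dimension $\kappa$, $\mathsf A^+$ its closed positive chamber, $P$ the corresponding minimal parabolic subgroup and $\mathsf N^-$ the opposite unipotent subgroup. Put $Z=G/P$. The translates of $\mathsf N^-P/P$ are the *big cells*. With $o$ the base point of $G/\mathsf K$, put $|g|=1+d(o,go)$.

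For $\tilde M=N\rtimes\Gamma$, let $\tilde M_0$ be the algebraic crossed product and $R_a$ the right multiplication by $a$. A function $f\in\ell^\infty\Gamma$ acts on $L^2\tilde M$ by $\sum u_g\xi_g\mapsto\sum f(g)u_g\xi_g$, and belongs to the basic construction $(\langle\tilde M,e_N\rangle,\mathrm{Tr})$. Finally, let
$$\mathcal F=\{f\in\ell^\infty\Gamma\mid \exists C\ \forall g,h:\ |f(gh)-f(g)|\leq C|h|/|g|\}.$$
This is a unital $*$-algebra invariant under left translations.

**1.1. Lemma.**

(1) *If $Y$ is a compact subset of a big cell and $U\subset Z$ is open and non-empty, then $\gamma Y\subset U$ for some $\gamma\in\Gamma$.*

(2) *There are a finite partition $\Gamma=\bigsqcup_i\Gamma^i$ and non-empty open sets $U_i\subset Z$ such that $\sum_{g\in\Gamma^i,\,|g|\leq r}1_{gU_i}\leq Cr^\kappa$ for all $r\ge1$.*

(3) *For some $k$ there is a non-empty open set $O\subset Z^k$ such that $\sum_{g\in\Gamma}1_{gO}$ is bounded.*

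(4) *There is no non-zero left invariant positive functional on $\mathcal F$.*

*Proof.* (1) Choose non-empty relatively compact open sets $O_1,O_2\subset G$ with $\overline{O_1}P/P\subset U$ and $\overline{O_2}^{-1}Y\subset\mathsf N^-P/P$. Let $a\in\mathsf A^+$ be regular. By the Howe–Moore theorem, $O_1a^nO_2^{-1}$ meets $\Gamma$ for large $n$. Since $a$ contracts $\mathsf N^-P/P$ to the base point, such elements map $Y$ into $U$.

(2) This is a form of the shadow lemma. Let $\mathsf N_0\subset\mathsf N^-$ be a compact identity neighborhood stable under conjugation by $\mathsf A^+$. Partition $\mathsf K$ into finitely many sets $\mathsf K_i$ for which there are non-empty open sets $U_i$ with $\mathsf K_iU_i\subset\mathsf N_0P/P$. Write $g=k_1ak_2\in\mathsf K\mathsf A^+\mathsf K$ and put $g$ in $\Gamma^i$ if $k_2\in\mathsf K_i$.

Suppose $kP\in gU_i$ with $k\in\mathsf K$. Then $kP=k_1anP$ for some $n\in\mathsf N_0$, so $p=k^{-1}k_1ana^{-1}$ lies in the compact set $P\cap\mathsf K\mathsf N_0$. We have $g=ka(a^{-1}pa)n^{-1}k_2$, and $a^{-1}pa$ stays bounded. Thus $go$ is at bounded distance from the flat $k\mathsf Ao$. As $\Gamma$ is discrete, at most $Cr^\kappa$ such $g$ satisfy $|g|\le r$.

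(3) Embed $Z$ equivariantly in the projective space of an irreducible representation. Being connected, analytic and spanning, $Z$ contains a projective frame. The group $G$ acts properly on the open set of frames.

(4) The map $\exp_o^{-1}$ is $1$-Lipschitz, so $\mathcal F$ contains $g\mapsto\phi(\exp_o^{-1}(go)/|g|)$ for every smooth $\phi$ on the closed unit ball. An invariant functional would give a finite $\Gamma$-invariant measure on the visual compactification of $G/\mathsf K$. There is none on $G/\mathsf K$. The $G$-orbits at infinity are flag varieties, which carry none by Furstenberg's lemma ([Z, §3.2]). ∎

**1.2. Definition.** Let $\mathcal H$ be a left $N\rtimes\Gamma$-module. A **realization** on $\mathcal H$ is a unital positive map $\Psi:C(Z)\to N'\cap\mathbb B(\mathcal H)$ with $\Psi(gf)=u_g\Psi(f)u_g^*$.

The term is borrowed from G. Kuhn and T. Steger ([KuS]). Closely related states are used in [BC] and [BIP].

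**1.3. Lemma.** *Let $\mathcal G$ be a group of unitaries on $\mathcal H$ commuting with $N\rtimes\Gamma$. Assume that $(N\cup\mathcal G)'$ has a faithful normal $\Gamma$-invariant state $\varphi$. Let $\mathcal X$ be a non-empty set of realizations, stable under conjugation by $\mathcal G$. Then, for every non-empty open $U\subset Z$, the ranges of the operators $\Psi(q)$, with $\Psi\in\mathcal X$, $q\in C_c(U)$ and $0\le q\le1$, span a dense subspace of $\mathcal H$.*

*Proof.* Let $p(U)\in(N\cup\mathcal G)'$ be the projection onto the closed span. The map $p$ is equivariant, and it takes unions to suprema by partitions of unity. If $U$ lies in a big cell $\Omega$, then 1.1(1) gives $\varphi(p(\Omega))\leq\varphi(p(U))$, so $p(U)=p(\Omega)$. The big cells are open, dense and cover $Z$. Hence $p(U)=p(Z)=1$ for all non-empty $U$. ∎

Fix functions $\theta_j\geq0$ on $\Gamma$, $j\geq0$, with $\sum_j\theta_j^2=1$, such that $\theta_j$ is a $C2^{-j}$-Lipschitz function of $|g|$ supported in $2^{j-1}\le|g|\le2^{j+1}$.

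**1.4. Proposition.** *Assume $(*)$ and let $\varepsilon>0$. There is $C_\varepsilon$ with the following property. For every finitely valued random element $a\in\pi(V)$ there are projections $p_j\in\langle\tilde M,e_N\rangle$ such that $\mathrm{Tr}(p_j)\leq 4\cdot2^{(2\kappa+4)j}$ and*
$$\sum_{j\geq J}\mathbb E\|(1-p_j)\theta_ja\|_2^2\leq2\varepsilon^2+C_\varepsilon2^{-J},\qquad\forall J.$$

*Proof.* Assume $\varepsilon\le1$. Let $\mathcal X$ be the set of realizations on $L^2\tilde M$ commuting with $R_{\pi(V)}$. It is stable under $R_{\pi(E)}$. It is non-empty: fix $z\in Z$ and average the realization $f\mapsto(f(gz))_{g}$ with an invariant mean on $V$.

By Lemma 1.3 there are vectors $h_i$ with $\sum_i\|h_i-1\|_2\leq\varepsilon$, each a finite sum of vectors $h=\Psi(q)\zeta$ with $\Psi\in\mathcal X$, $0\le q\le1_{U_i}$ and $\zeta\in\tilde M$.

Fix one such $h$. Let $\xi=\sum u_g\xi_g\in L^2\tilde M$ depend on $a$ and be supported in $\{g\in\Gamma^i:|g|\leq r\}$. Since $ha^*=\Psi(q)(\zeta a^*)$, we have
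$$\mathbb E\langle\xi,ah^*\rangle=\sum_g\langle\Psi(gq)\,u_g\,\mathbb E(\xi_g\zeta a^*),1\rangle .$$
By 1.1(2), $\sum_g\langle\Psi(gq)1,1\rangle\le Cr^\kappa$, the sum being over the support. So the Cauchy–Schwarz inequality gives
$$|\mathbb E\langle\xi,ah^*\rangle|^2\leq Cr^\kappa\sum_g\|\mathbb E(\xi_g\zeta a^*)\|_2^2.$$
If $(\xi',a')$ is an independent copy of $(\xi,a)$, the last sum equals $\mathbb E\,\tau(a'\zeta^*E_N(\xi'^*\xi)\zeta a^*)$. Also $\mathbb E\|E_N(\xi'^*\xi)\|_2^2=\|\mathbb E\,\xi e_N\xi^*\|_{2,\mathrm{Tr}}^2$. Therefore
$$|\mathbb E\langle\xi,ah^*\rangle|^2\leq Cr^\kappa\|\zeta\|^2\,\|\mathbb E\,\xi e_N\xi^*\|_{2,\mathrm{Tr}}.\tag{1.a}$$

Put $b=\sum_i1_{\Gamma^i}(ah_i^*)$, so that $\|b-a\|_2\leq\varepsilon$. The positive operator $\rho=\mathbb E\,(\theta_jb)e_N(\theta_jb)^*$ has trace at most $4$. Let $\lambda=2^{-(2\kappa+4)j}$ and $p_j=1_{(\lambda,\infty)}(\rho)$. Then $\mathrm{Tr}(p_j)\le4/\lambda$.

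The vectors $\xi^i=1_{\Gamma^i}\theta_j(1-p_j)\theta_jb$ satisfy $\|\mathbb E\,\xi^ie_N\xi^{i*}\|_{2,\mathrm{Tr}}\leq\|(1-p_j)\rho\|_{2,\mathrm{Tr}}\leq2\lambda^{1/2}$. By (1.a),
$$\mathbb E\|(1-p_j)\theta_jb\|_2^2=\sum_i\mathbb E\langle\xi^i,ah_i^*\rangle\leq C_\varepsilon2^{\kappa j/2}\lambda^{1/4}=C_\varepsilon2^{-j}.$$
Now sum over $j\geq J$ and use $\sum_j\|\theta_j(a-b)\|_2^2\le\varepsilon^2$. ∎

## §2. A regularity criterion for property (T) groups.

Let $H$ be a property (T) group with a finite generating set $S$. Write $H=F/\mathsf R$, with $F$ free on $S$. Let $\mathfrak D$ be the smallest $*$-subalgebra of the full C\*-algebra $C^*(\mathsf R)$ which contains $\mathsf R$ and whose matrix algebras are stable under holomorphic functional calculus.

The next lemma improves an almost invariant vector for $F$, at the cost of correcting the generators by expressions of bounded complexity in the relators. The use of a scaling limit follows Y. Shalom ([Sh]). For a related self-improvement argument for graphs, see [Kun].

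**2.1. Lemma.** *There are a constant $C$ and finitely many tuples $(z_s)_{s\in S}$ of unitary matrices over $\mathfrak D$ with the following property. Let $\xi$ be a vector in a unitary representation $\mathcal K$ of $F$ and put $\delta=\max_{s\in S}\|s\xi-\xi\|$. Then for one of these tuples, of size $l$, there is $\xi'\in\mathcal K^l$ with*
$$\|\xi'-\xi\oplus0\|\leq C\delta,\qquad\|z_ss\xi'-\xi'\|\leq\delta/2,\quad\forall s\in S.$$

We use three facts. Denote by $\omega^{1/2}$ the vector of a normal positive functional in the standard form, and by $\omega_\eta$ a vector functional. By [AY] and by the Wigner–Yanase–Dyson–Lieb concavity ([Ko]), respectively,
$$\|\omega_\eta^{1/2}-\omega_{\eta'}^{1/2}\|^2\leq2\|\eta-\eta'\|^2,\tag{2.a}$$
$$\|(\omega+\psi)^{1/2}-(\omega'+\psi')^{1/2}\|^2\leq\|\omega^{1/2}-\omega'^{1/2}\|^2+\|\psi^{1/2}-\psi'^{1/2}\|^2.\tag{2.b}$$
Also, if $\|y\eta-\eta'\|\le\varepsilon$ and $\|y^*\eta'-\eta\|\leq\varepsilon$, then
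$$\|e^{\pi Y/2}(\eta,0)-(0,\eta')\|\leq2\varepsilon,\quad\text{where } Y=\begin{pmatrix}0&-y^*\\ y&0\end{pmatrix}.\tag{2.c}$$
Indeed, the derivative of $t\mapsto e^{-tY}(\cos t\,\eta,\sin t\,\eta')$ has norm at most $\varepsilon$.

*Proof of Lemma 2.1.* Suppose the lemma fails. For every constant and every finite set of tuples, choose a counterexample with $\delta=1$. Fix a cofinal ultrafilter on this directed set. Let $\mathcal W$ be the $C^*(F)$-module of all families of vectors, modulo those tending to $0$. Let $\mathcal K\subset\mathcal W$ be the Hilbert space of bounded families. The counterexamples define $\xi\in\mathcal W$ with $g\xi-\xi\in\mathcal K$ for all $g\in F$.

By (2.c), it suffices to find, for small $\varepsilon$, a vector $\zeta_1\in(\xi\oplus0)+\mathcal K^l$ and matrices $y_s\in\mathbb M_l(\mathfrak D)$ with
$$\|y_ss\zeta_1-\zeta_1\|<\varepsilon,\qquad\|y_s^*\zeta_1-s\zeta_1\|<\varepsilon,\qquad\forall s\in S.\tag{2.d}$$

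*Part 1. The $\mathsf R$-invariant vectors.* Write $\mathcal K=\mathcal K_0\oplus\mathcal K_1$, where $\mathcal K_0$ is the space of $\mathsf R$-invariant vectors. Let $c(g)$ be the $\mathcal K_0$-component of $g\xi-\xi$. Then $c$ is a cocycle and $c(\mathsf R)$ is an additive group, so its closed convex hull $\mathcal T$ is an $F$-invariant real subspace.

By property (T), the affine action of $H$ on $\mathcal K_0/\mathcal T$ has a fixed point. After adding a vector of $\mathcal K_0$ to $\xi$, we may thus assume that $c(F)\subset\mathcal T$. Hence
$$0\in\overline{\mathrm{conv}}\;c(\mathsf Rs),\qquad\forall s\in S.\tag{2.e}$$
The formula $g*\zeta=g\zeta-c(g)$ defines an action of $F$ on $\xi+\mathcal K_1$.

*Part 2. A Hilbertian metric.* Let $\mathfrak R$ be the von Neumann algebra generated by $\mathsf R$ on $\mathcal K$. All functionals below are on $\mathfrak R'$. For a finite column $b$ over the augmentation ideal of $\mathbb C\mathsf R$, put
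$$t_b=(1+b^*b)^{-1/2},\qquad e_b=bt_b=(1+bb^*)^{-1/2}b,$$
so that $t_b^2+e_b^*e_b=1$. For $\zeta\in\xi+\mathcal K_1$, the entries of $e_b\zeta$ lie in $\mathcal K$, and $t_b\zeta-\zeta\in\mathcal K_1$. Put $\omega_\zeta^b=\omega_{e_b\zeta}$.

Order the columns by inclusion. Then $t_b\to0$ strongly on $\mathcal K_1$. If $b'=(b,b_1)$, let $f=(1+b_1t_b^2b_1^*)^{-1/2}b_1t_b^2$. The Schur complement formula for $(1+b'b'^*)^{-1}$ gives
$$t_b^2=t_{b'}^2+f^*f,\qquad\omega^{b'}_\zeta=\omega^b_\zeta+\omega_{f\zeta}.\tag{2.f}$$

Let $\mathcal Y$ be the set of pairs $(\zeta,\lambda)$, where $\zeta\in\xi+\mathcal K_1$ and $\lambda$ is a self-adjoint normal functional with $\omega_\zeta^b+\lambda\geq0$ for large $b$. Define
$$D_b((\zeta,\lambda),(\zeta',\lambda'))^2=\|(\omega^b_\zeta+\lambda)^{1/2}-(\omega^b_{\zeta'}+\lambda')^{1/2}\|^2+2\|t_b(\zeta-\zeta')\|^2 .$$
By (2.a), (2.b) and (2.f), $D_b$ decreases with $b$. Its limit $D$ is a Hilbertian pseudo-metric, so we may map $\mathcal Y$ isometrically into a real Hilbert space.

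Given two points and a large $b$, let $\omega^{1/2}$ be the average of the two square roots above. Then $(\zeta,\omega-\omega^b_\zeta)$ is an approximate midpoint. So the closure of $\mathcal Y$ is convex. The group $F$ acts on it by isometries, hence affinely, through $g(\zeta,\lambda)=(g*\zeta,\lambda\circ\mathrm{Ad}\,g^{-1})$.

*Part 3. Every $r\in\mathsf R$ fixes every point $(\zeta,0)$.* Choose $b_1$ such that $t_{b_1}(r*\zeta-\zeta)$ is small. Put $a=r-1$, $b=(Ta,Ta^*,b_1)$ with $T$ large, and $e=e_b$.

The vector $-e^*e\zeta$ minimizes $\|\eta\|^2+\|b(\zeta+\eta)\|^2$ over $\eta\in\mathcal K$. Compare it with a fixed $\eta_0$ which minimizes $\|a(\zeta+\eta)\|^2+\|a^*(\zeta+\eta)\|^2$ up to $\beta>0$. This gives $\|e^*e\zeta\|^2\leq C_\beta+\beta T^2$. Thus $\|e^*e\zeta\|$ and $\|e^*er\zeta\|$ are $o(T)$.

Let $c_1,c_2$ be the first two rows of $T^{-1}(1+bb^*)^{-1/2}$. Then $\|c_i\|\leq1/T$, $c_1e=at_b^2$ and $c_2e=a^*t_b^2$. The matrix $y=1+eae^*+ec_1+c_2^*e^*$ therefore satisfies
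$$ye\zeta=er\zeta+c_2^*e^*e\zeta,\qquad y^*er\zeta=e\zeta+c_1^*e^*er\zeta .$$
Both errors tend to $0$ as $T\to\infty$. Unitary matrices over $\mathfrak R$ preserve vector functionals on $\mathfrak R'$. So (2.c) and (2.a) show that $\|(\omega^b_{r*\zeta})^{1/2}-(\omega^b_\zeta)^{1/2}\|\to0$, which proves Part 3.

*Part 4. Conclusion.* By Part 3, $H$ acts on the closed convex hull of the orbit of $(\xi,0)$. By property (T) it has a fixed point there. So there is $(\zeta,\lambda)\in\mathcal Y$ which every $g\in F$ moves by less than $\varepsilon/4$. Fix $b$ with $\omega^b_\zeta+\lambda\geq0$, choose $\eta\in\mathcal K\otimes\ell^2$ implementing this functional, and put $\zeta_1=t_b\zeta\oplus\eta$.

For $g\in F$ put $\zeta_g=g\zeta_1-c(g)\oplus0=t_{gbg^{-1}}(g*\zeta)\oplus g\eta$. Choose $b'$ containing $b$ and $gbg^{-1}$ such that $D_{b'}(g(\zeta,\lambda),(\zeta,\lambda))<\varepsilon/4$. By (2.f), the column $(t_{b'}t_b^{-1},ft_b^{-1})$ is an isometry. Using it and its analogue for $gbg^{-1}$ on the first coordinate, we get isometries $U,U'$ over $\mathfrak D$ with
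$$U\zeta_1=t_{b'}\zeta\oplus\eta',\qquad U'\zeta_g=t_{b'}(g*\zeta)\oplus\eta'',$$
where $\omega_{\eta'}$ and $\omega_{\eta''}$ are the two functionals compared by $D_{b'}$.

By polar decomposition, some contraction $w\in\mathfrak R\,\bar\otimes\,\mathbb B(\ell^2)$ satisfies $\langle w\eta'',\eta'\rangle=\langle\omega_{\eta''}^{1/2},\omega_{\eta'}^{1/2}\rangle$. Then $w_g=U^*(1\oplus w)U'$ satisfies
$$\|w_g\zeta_g-\zeta_1\|<\varepsilon/2,\qquad\|w_g^*\zeta_1-\zeta_g\|<\varepsilon/2,$$
and $w_g$ fixes $\mathcal K_0\oplus0$.

By (2.e), there is a finitely supported probability measure $\nu$ on $\mathsf Rs$ with $\|\sum\nu(g)c(g)\|<\varepsilon/2$. Then $y_s=\sum\nu(g)w_g\,gs^{-1}$ satisfies (2.d). Only finitely many $g$ are involved. By truncation and Kaplansky's theorem, we may take $\zeta_1$ with finitely many coordinates and $y_s$ a finite matrix over $\mathfrak D$. ∎

For a matrix $x$ over $\tilde M=N\rtimes\Gamma$, let $\mathrm{Lip}(x)=\sup\|[f\otimes1,x]\|$, the supremum being over all $f\in\ell^\infty\Gamma$ with $|f(hg)-f(g)|\leq|h|$. By symmetry, $\|[f,R_x]\|\leq\lambda\,\mathrm{Lip}(x)$ whenever $|f(gh)-f(g)|\leq\lambda|h|$. Lip is finite on $\tilde M_0$, and $\mathrm{Lip}(e^{iy})\leq\mathrm{Lip}(y)$ for $y=y^*$. So unitaries with finite Lip are $\|\cdot\|_2$-dense in $\mathcal U(\tilde M)$.

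**2.2. Corollary.** *Let $\pi:H\to\mathcal U(\tilde M)$ be a homomorphism and $\varepsilon>0$. There are $C,c>0$ and an infinite column $W$ over $\tilde M$, with $\|W\|\le1$ and $\|W-1\oplus0\|_2\leq\varepsilon$, such that the following holds. For every $j$ and every word $w$ of length $k$ in $S$, there is a unitary $x_j(w)\in\tilde M\,\bar\otimes\,\mathbb B(\ell^2)$ with*
$$2^{-j}\,\mathrm{Lip}(x_j(w))+\|x_j(w)W-W\pi(w)\|_2\leq Ck2^{-cj}.$$

*Proof.* A homomorphism $x:F\to\mathcal U(\mathbb M_l(\tilde M))$ gives a representation $\xi\mapsto x(g)\xi\pi(g)^*$ on $(L^2\tilde M)^l$, in which $z\in\mathfrak D$ acts as $x(z)$. By the Leibniz rule and the resolvent identity, $\mathrm{Lip}(x(z))\leq C_z\max_s\mathrm{Lip}(x(s))$, with $C_z$ depending only on $z$.

Start with $\xi=1$ and with unitaries $x(s)$ of finite Lip very close to $\pi(s)$. Apply Lemma 2.1 repeatedly, each time replacing $x(s)$ by $x(z_ss)$. Each step halves the defect and multiplies Lip by at most a fixed constant. The vectors converge to a column $W$ with $\|W-1\oplus0\|_2\le\varepsilon/2$. After $i$ steps, extending $x$ by the identity, we have $\mathrm{Lip}(x(s))\leq C^{i+1}$ and $\|x(s)W-W\pi(s)\|_2\leq C2^{-i}$.

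It follows that $W^*W$ commutes with $\pi(H)$. So we may replace $W$ by the contraction $W\max(1,|W|)^{-1}$. Finally, take $i=\lfloor cj\rfloor$ with $c$ small. ∎

## §3. Proof of the intertwining theorem.

Assume $(*)$ and suppose that $\pi(V)''\nprec N$. Let $S$ be a finite symmetric generating set of $\Gamma$, and let $g_1,g_2,\dots$ be independent and uniform in $S$. For $v\in V$ and $m\geq1$, let $\ell$ be independent of these and uniform in $\{m+1,\dots,2m\}$. Put
$$a=\pi(g_1\cdots g_\ell\cdot v),\qquad a^s=\pi(s)a\pi(s)^*,\qquad\Theta_J=\sum_{j\geq J}\theta_j^2.$$
Limits in $m$ and $J$ are taken along a fixed free ultrafilter.

*Part 1. For every $J$ there is $v=v_J$ with $\lim_m\mathbb E\langle\Theta_Ja,a\rangle\geq1/2$.*

*Proof of Part 1.* Let $p=1_{\{|g|\leq2^J\}}$. The positive definite function $v\mapsto\mathrm{Tr}(\pi(v)p\pi(v)^*p)$ dominates $\|p\,\pi(v)\|_2^2$. It is the Fourier transform of a measure $\sigma$ on the torus $\hat V$, and $\sigma(\{0\})=0$ because $\pi(V)''\nprec N$.

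By [EM, Lemma 4.2], there are $\beta>0$ and $k$ such that $\mathbb E\|g_1\cdots g_kx\|^{-\beta}\leq\frac12\|x\|^{-\beta}$ for all $x\neq0$ in the Lie algebra of $\hat V$. So $\phi=d(\cdot,0)^{-\beta}$ satisfies $\mathbb E\,\phi(g_1\cdots g_kx)\leq\frac12\phi(x)+C$ on $\hat V\setminus\{0\}$. Hence the limit in $m$ of the averaged translates of $\sigma$ has no atom at $0$. Its Fourier transform has mean zero, so it is less than $1/2$ at some $v$. □

From now on $v=v_J$.

*Part 2. For all $s\in S$, $y\in\tilde M_0$ and $f\in\mathcal F$,*
$$\lim_J\lim_m\big(\mathbb E\langle yf\Theta_Ja^s,a^s\rangle-\mathbb E\langle yf\Theta_Ja,a\rangle\big)=0.$$

*Proof of Part 2.* Put $T=yf$ and assume $\|y\|,\|f\|\leq1$. Fix $\varepsilon>0$. Take $W$ and $x_j$ from Corollary 2.2 for $\pi|_\Gamma$, and $p_j$ from Proposition 1.4. For a unitary $b$ put $\hat b=WbW^*$, so that $\|\hat b-b\otimes e_{11}\|_2\leq2\varepsilon$. Operators on $L^2\tilde M$ act on such matrices entrywise. Put
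$$\omega_j=\mathbb E\langle T\theta_j\hat a,\theta_j\hat a\rangle,\qquad \omega_j^s=\mathbb E\langle T\theta_j\widehat{a^s},\theta_j\widehat{a^s}\rangle .$$

Let $\rho_j$ and $\rho_j'$ be the random functionals on $\langle\tilde M,e_N\rangle\,\bar\otimes\,\mathbb B(\ell^2)$ given by the vectors $\theta_j\hat a$ and $p_j\theta_ja\otimes e_{11}$. By Proposition 1.4 and Cauchy–Schwarz,
$$\sum_{j\geq J}\mathbb E\|\rho_j-\rho_j'\|\leq7\varepsilon+C2^{-J/2}.\tag{3.a}$$
Here and below, $C$ may depend on $\varepsilon,y,f$, but not on $v,m,j,J$.

Let $d_k=\mathbb E(\,\cdot\mid g_1,\dots,g_k)-\mathbb E(\,\cdot\mid g_1,\dots,g_{k-1})$. The density of $\rho_j'$ has norm and trace at most $1$, and it is supported under $p_j\otimes e_{11}$. The martingale inequality of É. Ricard and Q. Xu ([RX]) states that $(q-1)\sum_k\|d_kx\|_q^2\leq\|x\|_q^2$ for $1<q\leq2$. Take $q=1+1/j$. Since $\mathrm{Tr}(p_j)^{1-1/q}$ is bounded, Hölder's inequality gives $\sum_k(\mathbb E\|d_k\rho_j'\|)^2\leq Cj$. (For matrices this is the kind of bound used in online learning of quantum states, see [ACHKN].) Thus
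$$j^{-4}\sum_{k\leq j^4}\mathbb E\|d_k\rho_j\|\leq2\,\mathbb E\|\rho_j-\rho'_j\|+Cj^{-3/2}.\tag{3.b}$$

Next, let $k\leq m$, $x=x_j(g_1\cdots g_{k-1})$ and $a'=\pi(g_k\cdots g_\ell\cdot v)$. We have $\|\hat a-x\widehat{a'}x^*\|_2\leq Ck2^{-cj}$. The commutators $[\theta_j,x]$, $[\theta_j,R_{x^*}]$ and $[f\theta_j,R_{x^*}]$ obey the same bound. Hence
$$|\rho_j(xTx^*)-\langle T\theta_j\widehat{a'},\theta_j\widehat{a'}\rangle|\leq Ck2^{-cj}.$$
The contraction $xTx^*$ depends only on $g_1,\dots,g_{k-1}$. Given these, the law of $a'$ is within $k/m$ of that of $a$ in total variation. Given also $g_k=s$, it is within $k/m$ of that of $a^s$. Evaluating $d_k\rho_j$ at $xTx^*$, we get
$$|\omega_j^s-\omega_j|\leq|S|\,\mathbb E\|d_k\rho_j\|+Ck(2^{-cj}+1/m).$$
Let $J'=\lfloor m^{1/10}\rfloor$. Average over $k\le j^4$ and use (3.a) and (3.b) to obtain
$$\sum_{J\le j< J'}|\omega^s_j-\omega_j|\leq14|S|\varepsilon+CJ^{-1/2}+Cm^{-1/2}.$$

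The terms $j\geq J'$ are negligible. Indeed, using $x_{J'}(g_1\cdots g_\ell)$ in the same way,
$$\langle\Theta_{J'}\hat a,\hat a\rangle\leq\langle\Theta_{J'}\widehat{\pi(v)},\widehat{\pi(v)}\rangle+Cm2^{-cJ'},$$
which tends to $0$ as $m\to\infty$. The same holds for $a^s$.

Finally, $\|\sum_{j\geq J}\theta_jT\theta_j-T\Theta_J\|\leq C2^{-J}$, and removing the hats costs at most $8\varepsilon$. As $\varepsilon$ is arbitrary, Part 2 follows. □

*Part 3. Conclusion.* For $f\in\mathcal F$ define, in the weak operator topology,
$$\Psi(f)=\lim_J\lim_m\mathbb E\,R_a^*f\Theta_JR_a.$$
This is a positive map whose range commutes with $N$. It satisfies $\Psi(gf)=u_g\Psi(f)u_g^*$, and $\Psi(1)\neq0$ by Part 1.

Approximating $u\in\mathcal U(\tilde M)$ by unitaries of finite Lip, we see that
$$\lim_J\sup_{\|y\|,\|z\|\leq1}|\langle f\Theta_J(yu),zu\rangle-\langle f\Theta_Jy,z\rangle|=0.\tag{3.c}$$
Since $\pi(V)$ is abelian, (3.c) shows that $\Psi(f)$ commutes with $R_{\pi(V)}$. For $u=\pi(s)$, (3.c) and Part 2 give $\langle yR_u^*\Psi(f)R_u1,1\rangle=\langle y\Psi(f)1,1\rangle$ for all $y\in\tilde M_0$. An equivariant map commuting with $N$ is determined by its values on the vector $1$. So $\Psi(f)$ commutes with $R_{\pi(E)}$.

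Composing $\Psi$ with the state in $(*)$ now contradicts 1.1(4). ∎

## §4. Cocycles over toral actions.

In this Section $G$ acts on $\mathbb R^d$ by the contragredient representation. Let $\mathsf T$ be the quotient of $\mathbb R^d$ by a lattice invariant under a finite index subgroup $\Gamma_1\subset\Gamma$.

**4.1. Proposition.** *Let $H$ be a property (T) group with a surjection onto $\Gamma_1$. Let $\sigma:H\times\mathsf T\to\mathrm U(m)$ be a measurable cocycle, viewed also as a representation on $L^2(\mathsf T;\mathbb C^m)$. Assume that*

- *the kernel of $H\to\Gamma_1$ acts by scalar multiples of characters of $\mathsf T$;*
- *only scalars in $L^\infty(\mathsf T)\otimes\mathbb M_m$ commute with $\sigma(H)$;*
- *either $G=\mathrm{SL}_d(\mathbb R)$ or $m=1$.*

*Then there is a continuous projective unitary representation $\hat T$ of $\mathbb R^d$ such that $\hat T_t$ covers the translation by $t$ and $\sigma(h)\hat T_t\sigma(h)^*=\hat T_{ht}$ modulo scalars.*

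For $H=\Gamma_1\subset\mathrm{SL}_n(\mathbb Z)$ with $n\geq5$, compare the cocycle superrigidity theorem of [PV2]. We first prove Hölder regularity. We then use holonomies along contracted directions, following A. Katok and R. Spatzier ([KS]).

*Proof. Part 1. Regularity.* Repeat the proof of Corollary 2.2 with Lipschitz cocycles $x:F\times\mathsf T\to\mathrm U(k)$ and their Lipschitz constants. We get a non-zero $L^2$-function $W:\mathsf T\to\mathbb B(\mathbb C^m,\ell^2)$ and, for each $i$, a cocycle $x$ which is $C^{i+1}$-Lipschitz on generators and satisfies
$$\|x(s,\cdot)W-W(s\,\cdot)\sigma(s,\cdot)\|_2\leq C2^{-i}.$$
Then $W^*W$ commutes with $\sigma(H)$, so we may normalize $W^*W=1$.

Let $\mathcal P_t$ be the set of contractive bundle maps covering the translation by $t$, modulo $\mathbb T$, with the quotient $L^2$-metric $d$. It is complete, and composition is $1$-Lipschitz in each variable. Conjugation by $\sigma$ gives isometries $\gamma:\mathcal P_t\to\mathcal P_{\gamma t}$ for $\gamma\in\Gamma_1$.

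Put $T_t=W(\cdot+t)^*W\in\mathcal P_t$. For a generator $s$ we have $d(sT_t,T_{st})\leq C2^{-i}+C^{i+1}|t|$ for all $i$, hence $d(sT_t,T_{st})\le C|t|^c$. By [LMR], the word length of $\gamma\in\Gamma_1$ is $O(1+\log\|\gamma\|)$. Thus
$$d(\gamma T_t,T_{\gamma t})\leq C\|\gamma\|^C|t|^c.\tag{4.a}$$

*Part 2. Induction to $G$.* Let $\hat{\mathcal P}_u$ be the space of measurable maps $y\mapsto\tau(y)\in\mathcal P_{y^{-1}u}$ on $G$ with $\tau(y\gamma)=\gamma^{-1}\tau(y)$, with the metric integrated over $G/\Gamma_1$. Left translation gives isometries $g:\hat{\mathcal P}_u\to\hat{\mathcal P}_{gu}$.

By reduction theory, there is a fundamental domain on which some positive power of $\|y\|$ is integrable. Define $\tau_u(y)=T_{y^{-1}u}$ there. Since $d$ is bounded, (4.a) gives, with a smaller $c$ and uniformly for $g$ in compact sets,
$$d(g\tau_u,\tau_{gu})\leq C|u|^c.\tag{4.b}$$
Also $\tau_0=1$, and $d(\tau_u\tau_{u'},\tau_{u+u'})\to0$ as $u,u'\to0$.

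*Part 3. Holonomy.* Let $a\in\mathsf A$. If $a$ contracts $u$, then $\hat\tau^a_u=\lim_ka^{-k}\tau_{a^ku}$ exists by (4.b). The map $u\mapsto\hat\tau^a_u$ is multiplicative on the contracted subspace, so it takes unitary values. By (4.b) it is equivariant under the centralizer of $a$, and $d(\hat\tau^a_u,\tau_u)\to0$ as $u\to0$.

If $b\in\mathsf A$ also contracts $u$, then $\hat\tau^a_u=b^{-k}\hat\tau^a_{b^ku}\to\hat\tau^b_u$. So we may drop the superscript. In particular, $\hat\tau$ is defined on every weight space $\mathbb R^d_\chi$ with $\chi\neq0$.

Suppose $G=\mathrm{SL}_d(\mathbb R)$. As $d\geq3$, any two weight spaces are contracted by a common $a$. So $\hat\tau$ extends to a homomorphism on $\mathbb R^d$. For each root $\alpha$, each weight space is contracted by some $a\in\ker\alpha$, which centralizes the root subgroup of $\alpha$. So $\hat\tau$ is $G$-equivariant.

Suppose $m=1$. We claim that if $1\neq a\in\mathsf A$ fixes $u$, then $\hat{\mathcal P}_u$ has at most one $a$-invariant unitary. The ratio of two such is a family of unimodular functions on $\mathsf T$. The moduli of their Fourier coefficients form an $a$-invariant vector in $\bigoplus_vL^2(G/\mathrm{Stab}_{\Gamma_1}(v))$, where $v$ runs over representatives of the $\Gamma_1$-orbits in $\hat{\mathsf T}$. For $v\ne0$ the stabilizer has infinite covolume, so that component vanishes by the Howe–Moore theorem. The ratio is therefore scalar, as claimed.

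For a root $\alpha$, the vectors fixed by $\ker\alpha$ which have a $\ker\alpha$-invariant unitary lift form a subgroup. It contains $\mathbb R^d_\chi$ for all non-zero $\chi\in\mathbb R\alpha$, and it is stable under $\exp\mathfrak g_\alpha$. So it contains $\mathfrak g_\alpha\mathbb R^d_{-\alpha}$, and the lifts of these vectors are $\mathsf A$-invariant by uniqueness. The spaces $\mathfrak g_\alpha\mathbb R^d_{-\alpha}$ span $\mathbb R^d_0$, since $G$ fixes no vector. This defines $\hat\tau$ on $\mathbb R^d_0$, where it is a homomorphism by uniqueness.

As the rank is at least $2$, any two weight spaces are either both contracted or both fixed by some $a\neq1$. In both cases their lifts commute, so $\hat\tau$ extends to a homomorphism on $\mathbb R^d$. It is $\exp\mathfrak g_\alpha$-equivariant on $\mathbb R^d_\chi$, by contraction if $\chi\notin\mathbb R\alpha$ and by uniqueness otherwise.

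*Part 4. Descent.* In both cases $\hat\tau$ is a Borel $G$-equivariant homomorphism. By Fubini's theorem, $\hat T_t=\hat\tau_{yt}(y)$ is essentially independent of $y$, and it is multiplicative and $\Gamma_1$-equivariant almost everywhere. So it agrees almost everywhere with a continuous homomorphism ([Z, Appendix B]). ∎

## §5. Proof of W\*-superrigidity.

Put $M=LE=A\rtimes\Gamma$, where $A=LV=L^\infty(X)$ and $X=\hat V$. The action on $X$ is free and ergodic, so $A$ is a Cartan subalgebra. Suppose $\mathcal M=L\Lambda=M^t$. Then $\Lambda$ is ICC and has property (T) ([CJ]). Let $D\subset\mathcal M$ be the Cartan subalgebra corresponding to $A$. Let $\mathcal H$ be the $M$-$\mathcal M$-bimodule defining the amplification. The group $E\times\Lambda$ acts on $\mathcal H$ by $\xi\mapsto u_g\xi v_s^*$.

For a tracial inclusion $B\subset\mathcal N$, call a norm bounded subset of $\mathcal N$ **tight over $B$** if $f_j\to1$ uniformly on it, for some (equivalently, every) sequence of finite trace projections $f_j\nearrow1$ in $\langle\mathcal N,e_B\rangle$. For a subalgebra $Q$, the elements $x$ such that $(Q)_1x$ is tight over $B$ form a weakly closed subspace. It is stable under left multiplication by the normalizer of $Q$ and right multiplication by the normalizer of $B$. It is non-zero iff $Q\prec B$.

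Let $\Delta:\mathcal M\to\mathcal M\,\bar\otimes\,\mathcal M$ be given by $\Delta(v_s)=v_s\otimes v_s$.

*Part 1. The set $\Delta((D)_1)$ is tight over $\mathcal M\,\bar\otimes\,D$ and over $D\,\bar\otimes\,D$.*

*Proof of Part 1.* The vector $1\otimes1$ is cyclic and tracial for the algebra generated by the left action of $\mathcal M\otimes1$ and the right action of $\Delta(\mathcal M)$. So the commutant of this algebra is finite. This remains true when $\Delta$ is amplified to a unital embedding of $M$ into $\mathcal M\,\bar\otimes\,M=(\mathcal M\,\bar\otimes\,A)\rtimes\Gamma$. The commutant contains the left action of $1\otimes u_g$, so any faithful normal tracial state on it gives $(*)$.

By Theorem C, $\Delta(D)\prec\mathcal M\,\bar\otimes\,D$. As $D$ is regular and $\Delta(\mathcal M)$ has trivial relative commutant, $\Delta((D)_1)$ is tight over $\mathcal M\,\bar\otimes\,D$. The second assertion follows because $\Delta$ is symmetric. □

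*Part 2. There is an amenable normal subgroup $\Lambda_1\subset\Lambda$ such that $Q=L\Lambda_1$ satisfies $D\prec Q$ and $Q'\cap\mathcal M\subset Q$.*

*Proof of Part 2.* Let $\mathcal S$ be the set of subgroups $\Sigma$ with $D\prec L\Sigma$. We first show that $(D)_1$ is tight over $L\Sigma$ for $\Sigma\in\mathcal S$.

Take a projection $z\neq0$ such that $(D)_1z$ is tight over $L\Sigma$. By Part 1, for $\varepsilon>0$ there is a projection $f$ onto an orthogonal sum $\bigoplus_{i\leq j}w_iL^2D$, with $w_i$ partial isometries normalizing $D$, such that
$$\sum_s|\tau(av_s^*)|^2\|(1-f)v_s\|_2^2\leq\varepsilon,\qquad\forall a\in(D)_1.$$
The set $\{(fv_s)z\}_s\subset\sum_iw_i(D)_1z$ is tight over $L\Sigma$. So there is a finite set $I\subset\Lambda$ with $|\langle(fv_s)z,v_s\rangle|\leq\tau(z)/2$ for $s\notin I\Sigma$. Since $\langle v_sz,v_s\rangle=\tau(z)$, such $s$ satisfy $\|(1-f)v_s\|_2\geq\tau(z)/2$. Thus $\sum_{s\notin I\Sigma}|\tau(av_s^*)|^2\leq4\varepsilon/\tau(z)^2$, which proves tightness.

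It follows that $\mathcal S$ is closed under finite intersections. It is also closed under conjugation. Writing $C(\cdot)$ for centralizers, $\Lambda_1=\{s:C(s)\in\mathcal S\}$ is therefore a normal subgroup.

We use that $B_1\prec B_2$ implies $B_2'\cap\mathcal N\prec B_1'\cap\mathcal N$ ([V, Lemma 3.5]). If $\Sigma\subset\Lambda_1$ is finitely generated, then $D\prec LC(\Sigma)$, so $L\Sigma\prec D$ and $\Sigma$ is amenable. Hence $\Lambda_1$ is amenable.

In the same way, Part 1 gives $D\,\bar\otimes\,D\prec\Delta(D)'\cap(\mathcal M\,\bar\otimes\,\mathcal M)$. The $\Delta(\mathcal M)$-bimodule generated by $v_s\otimes1$ is $L^2\langle\mathcal M,e_{LC(s)}\rangle$. It has non-zero $D$-central vectors only if $s\in\Lambda_1$. So the relative commutant of $\Delta(D)$ lies in the von Neumann algebra $B$ of the group $\{(s,s'):ss'^{-1}\in\Lambda_1\}$.

If unitaries $a_n\in D$ witnessed $D\nprec Q$, then $a_n\otimes1$ would witness $D\,\bar\otimes\,D\nprec B$. Thus $D\prec Q$. Finally, $Q'\cap\mathcal M$ is supported on the elements $s$ centralizing a finite index subgroup of $\Lambda_1$, and these lie in $\Lambda_1$. □

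*Part 3. We have $Q\prec D$.*

*Proof of Part 3.* Let $\mathcal D$ be the algebra of $A$-$Q$-bimodular operators on $\mathcal H$. Since $D\prec Q$ and both are regular, the trace $\mathrm{Tr}$ given by the $Q$-dimension is semifinite on $\mathcal D$. We claim that $\mathcal D$ is finite.

Otherwise there are a projection $f\neq0$ of finite trace and infinitely many $T_i\in\mathcal D$ with $T_{i'}^*T_i=\delta_{ii'}f$. Let $(\eta_j)$ be an orthonormal basis of $f\mathcal H$ over $Q$, with supports $q_j\in Q$. Let $w_i$ be the row $(T_i\eta_j)_j$. Up to a fixed normalization, $\tau(xw_iw_{i'}^*)=\mathrm{Tr}(T_{i'}^*xT_i)$ for $x\in M$. This functional is $A$-central, so $w_iw_{i'}^*\in L^1A$. Testing on $A$ gives $w_iw_{i'}^*=\delta_{ii'}w_1w_1^*$. The right supports of the $w_i$ are then non-zero, equivalent and orthogonal. They lie under the finite trace projection $\bigoplus_j q_j$, a contradiction.

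There is a realization on $\mathcal H$, obtained by compressing one on a multiple of $L^2M$. Average it over the amenable group $\Lambda_1$ and compose with the center-valued trace of $\mathcal D$. This gives a realization with values in the center of $\mathcal D$.

Lemma 1.3 applies to the set of such realizations, with $\mathcal G=\Lambda$, since $(A\cup\mathcal G)'=A$. Take $O=U_1\times\dots\times U_k$ as in 1.1(3). We can successively choose central realizations $\Psi_i$ and functions $0\le q_i\le1_{U_i}$ such that $T=\Psi_1(q_1)\cdots\Psi_k(q_k)\neq0$.

The $\Psi_i$ have commuting ranges, so they define an equivariant positive map on $C(Z^k)$. Hence $\sum_{g\in\Gamma}u_gTu_g^*$ is bounded, and $T$ has finite trace in the commutant of $A$. A spectral projection of $T$ gives a non-zero $A$-$Q$-bimodule of finite dimension over $A$. □

*Part 4. There are an abelian normal subgroup $\Lambda_0\subset\Lambda$, a subgroup $H\subset\Gamma\times\Lambda$ containing $\Lambda_0$, and a non-zero $V\rtimes H$-invariant subspace $\mathcal H_0\subset\mathcal H$ such that:*

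- *$\mathcal H_0$ has finite dimension over $A$ and over $L\Lambda_0$;*
- *the maps $H\to\Lambda$ and $H/\Lambda_0\to\Gamma$ have finite kernels and finite index images.*

*Proof of Part 4.* By Part 3 and regularity, $Q$ is homogeneous of finite type I. So $\Lambda_1$ is virtually abelian ([Ka]). Let $\Lambda_0$ be the center of its FC-center, a characteristic subgroup of finite index.

Write $\mathcal Z(Q)=L^\infty(\tilde Y)$. Since $Q'\cap\mathcal M\subset Q$, the action of $\bar\Lambda=\Lambda/\Lambda_1$ on $\tilde Y$ is free, and a maximal abelian subalgebra of $Q$ is Cartan in $\mathcal M$. By [P1, Theorem A.1] it is unitarily conjugate to $D$. Thus $\Gamma\curvearrowright X$ and $\bar\Lambda\curvearrowright\tilde Y$ are stably orbit equivalent, and $\mathcal D=L^\infty(\Omega)$, where $\Omega$ is the associated measure equivalence coupling.

A. Furman's theorem ([Fu1, Theorems 3.1 and 4.1], [Fu2, §4]) gives the following alternative for such an ergodic coupling. Either $X$ has a $\Gamma$-equivariant quotient $\mathrm{Ad}\,G/\Gamma'$, with $\Gamma'$ a lattice, or some set $\Omega_0\subset\Omega$ of finite positive measure is invariant under a subgroup of $\Gamma\times\bar\Lambda$ whose two projections have finite kernels and finite index images.

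The first case is impossible. As $\Gamma$ is not cocompact, it contains a non-trivial unipotent element. This element is distal on $X$ and mixing on $\mathrm{Ad}\,G/\Gamma'$. In the second case, let $H$ be the preimage of the subgroup and put $\mathcal H_0=1_{\Omega_0}\mathcal H$. □

*Part 5. After shrinking $\mathcal H_0$ and passing to a finite index subgroup of $H$, the following holds. The kernel $K$ of $H\to\Gamma$ is isomorphic to $\mathbb Z^d$, and $\mathcal H_0=L^2(\mathsf T;\mathbb C^m)$, where $\mathsf T$ is a torus finitely covering $X$ and $H$ acts through a cocycle. Both $V$ and $K$ act by scalar multiples of characters, and both embed in this way with finite index in $\hat{\mathsf T}$.*

*Proof of Part 5.* Let $Y=\hat\Lambda_0$. Let $\lambda$ be the spectral measure of $V\times\Lambda_0$ on $\mathcal H_0$, evaluated by the $A$-dimension. It is a finite $H$-invariant measure on $X\times Y$. Both projections are finite-to-one almost everywhere. Finite index subgroups of $H$ act ergodically on $X$ and on $Y$, as $E$ and $\Lambda$ are ICC. So the marginals of $\lambda$ are Haar measures, and the number of ergodic components of $\lambda$ under such subgroups is bounded. We may therefore assume that $\lambda$ is ergodic for every finite index subgroup of $H$.

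For $\omega\in X\times Y$, let $\omega^\perp\subset V\times\Lambda_0$ be its kernel. Almost surely, $\omega^\perp\otimes\mathbb Q$ meets both axes trivially, so it is finite dimensional. It takes countably many values and is equivariant, so it is constant. Let $V'\subset\mathbb Q^d$ be its first projection. By Borel density, $V'$ is $\mathbf G^0$-invariant. We claim that $V'=\mathbb Q^d$.

Suppose $\hat\lambda(v,s)\neq0$. Let $h\in H$ have unipotent image in $\Gamma$. Then $h$ has zero entropy on $X$, hence on $(X\times Y,\lambda)$ and on $Y$. The elements of $\Lambda_0$ killed by some $(h^k-1)^l$ form an invariant subgroup, and the quotient has no non-zero finite orbit. Its dual is a closed subgroup of $Y$ on which $h$ is ergodic. Ergodic automorphisms of non-trivial compact abelian groups have positive entropy (see [Sc]), so this quotient is trivial.

After replacing $h$ by a power, $k\mapsto h^k(v,s)$ is thus a polynomial sequence, along which $\hat\lambda$ is constant and non-zero. By Weyl's equidistribution theorem, $\omega((h-1)(v,s))$ is a root of unity on a set of positive measure. So $(h-1)v\in V'$. These unipotents generate a Zariski dense subgroup, and $G$ fixes no vector of $\mathbb R^d/V'_{\mathbb R}$. Hence $v\in V'$. It follows that $\lambda$ is invariant under translation by the annihilator of $V'\cap V$ in $X$. This annihilator is then finite, which proves the claim.

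On a set of positive measure, $\omega^\perp$ therefore contains a fixed finitely generated subgroup whose projection to $V$ has finite index. Let $\Sigma$ be its projection to $\Lambda_0$. On that set, $y|_\Sigma$ determines $x$, and hence $y$, up to finitely many choices. So $\Sigma^\perp\subset Y$ is finite and $\Lambda_0$ is finitely generated. As $\Lambda$ is ICC, $\Lambda_0\cong\mathbb Z^d$.

Now $\omega^\perp$ itself takes countably many values, so it is constant. It is the graph $\mathcal W$ of an $H$-equivariant isomorphism between finite index subgroups of $V$ and $\Lambda_0$. Thus $K$ centralizes its finite index subgroup $\Lambda_0$. The torsion elements of $K$ then form a finite subgroup, which is trivial as $\Lambda$ is ICC. So $K\cong\mathbb Z^d$.

The spectrum of $V\times K$ on $\mathcal H_0$ lies in $\mathcal W^\perp$, a finite union of torsion translates of a torus $\mathsf T$. It is absolutely continuous and has finite multiplicity. Restrict to one translate, and to a finite index subgroup of $H$ fixing a torsion point in it. □

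*Proof of Theorem B.* The group $H$ has property (T). Apply Proposition 4.1 to the determinant of the cocycle in Part 5. The projective representation $\hat T$ defines a central extension of $\mathbb R^d$ by $\mathbb T$, on which $H$ acts. So $H$ acts affinely on the space of linear splittings of its Lie algebra. The linear part of this action is $H\to\Gamma$, acting on $V\otimes\mathbb R$. The group $K$ acts faithfully by translations, through a lattice commensurable with $V$.

Applying a $\mathbb Q$-linear projection $\mathbb R\to\mathbb Q$, we may take the translation part rational. Since $H$ is finitely generated, it then embeds with finite index in $\frac1qV\rtimes\Gamma\cong E$ for some $q$. In particular $H$ is ICC, so $H\to\Lambda$ is injective. ∎

*Proof of Theorem A.* Replace $\mathcal H_0$ by an irreducible summand for $L^\infty(\mathsf T)$ and $H$, and apply Proposition 4.1. The commutator of $\hat T$ is an $\mathrm{SL}_n(\mathbb R)$-invariant alternating form on $\mathbb R^n$, so it vanishes. We may thus take $\hat T$ to be a genuine representation.

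For $t$ in the lattice defining $\mathsf T$, the operators $\hat T_t$ lie in $L^\infty(\mathsf T)\otimes\mathbb M_m$. Their joint eigenvalues are translation invariant, hence constant. So $\hat T$ has pure point spectrum, contained in finitely many cosets of $\hat{\mathsf T}$. Each eigenspace has dimension at most $m$, because pointwise inner products of its vectors are constant.

The group $V\rtimes H$ permutes the eigenspaces, and each of $V$ and $K$ has finitely many orbits on them. So the stabilizer $\Xi\subset E\times\Lambda$ of an eigenspace $\mathcal K$ projects onto finite index subgroups of both $E$ and $\Lambda$.

Let $p$ be the projection onto $\mathcal K$. The function $g\mapsto\|pu_gp\|$ on $E$ vanishes at infinity and is invariant under conjugation by a finite index subgroup. As $E$ is ICC, it vanishes for $g\neq e$. Hence $\dim\mathcal K\leq\dim_M\mathcal H$, and likewise $\dim\mathcal K\leq\dim\mathcal H_{\mathcal M}$. These two module dimensions are $t$ and $1/t$. Thus $t=1$, and $\mathcal K$ is spanned by a trace vector, that is, by a unitary.

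Conjugating by this unitary, we may assume that $M=\mathcal M$ and $u_g\in\mathbb Tv_{\delta(g)}$, for an isomorphism $\delta$ between finite index subgroups. Let $k\in E$ be arbitrary. For $g$ in a finite index subgroup, $v_{\delta(kgk^{-1})}u_kv_{\delta(g)}^*\in\mathbb Tu_k$. So the Fourier support of $u_k$ in $\Lambda$ consists of finite orbits of the maps $s\mapsto\delta(kgk^{-1})s\delta(g)^{-1}$. If $s,s'$ lie in this support, then $s^{-1}s'$ has a finite conjugacy class, so $s=s'$.

Thus $u_k=\eta(k)v_{\delta(k)}$ for all $k\in E$. Necessarily $\eta$ is a character and $\delta$ is an isomorphism. ∎

## §6. An application and an example.

Taking $\Lambda=E$ in Theorem A gives the following.

**6.1. Corollary.** *For $E$ as in Theorem A, the fundamental group of $LE$ is trivial and $\mathrm{Out}(LE)=\mathrm{Hom}(E,\mathbb T)\rtimes\mathrm{Out}(E)$.*

**6.2. Example.** Theorem A fails for $E=V\rtimes\Gamma$, where $V=\mathbb Z^{2n}$, $\Gamma=\mathrm{Sp}_{2n}(\mathbb Z)$ and $n\geq2$. The construction is an infinite version of the isocategorical groups of P. Etingof and S. Gelaki ([EG]). It is included to show that Theorem B is sharp, and no priority is claimed for it.

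Let $\omega$ be the symplectic form and $q:V/2V\to\mathbb Z/2$ a quadratic refinement. Give $\mathbb R^{2n}\times\mathbb R$ the Heisenberg product $(x,z)(x',z')=(x+x',z+z'+\frac12\omega(x,x'))$. The pairs $(v,z)$ with $v\in V$ and $z\in\frac12q(v)+\mathbb Z$ form a lattice. Let $\Lambda\subset\frac12V\rtimes\Gamma$ be the group of automorphisms $(x,z)\mapsto(gx,z+\omega(w,gx))$ preserving it. This is an extension of $\Gamma$ by $V$.

The group $\Lambda$ acts on the Heisenberg nilmanifold, a circle bundle over $\mathbb T^{2n}$. A measurable trivialization gives a cocycle $c:\Lambda\times\mathbb T^{2n}\to\mathbb T$ with $c(w,x)=e^{2\pi i\omega(w,x)}$ for $w\in V$. For $s\in\Lambda$ with image $g\in\Gamma$, put $v_s=u_g\,c(s,\cdot)$. These unitaries form a representation of $\Lambda$, have trace zero for $s\neq e$, and generate $L^\infty(\mathbb T^{2n})\rtimes\Gamma\cong LE$. So $L\Lambda\cong LE$.

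An isomorphism $\Lambda\cong E$ would preserve the largest nilpotent normal subgroup $V$, and so would split $\Lambda$. We have $H^1(\Gamma,V)=0$, because $-1\in\Gamma$ and $\Gamma$ fixes no non-zero vector of $V/2V$. A splitting would therefore give a $\Gamma$-invariant quadratic refinement. None exists, since $\Gamma$ is transitive on the non-zero vectors of $V/2V$ and $n\geq2$.

**6.3. Remark.** Our arguments do not cover cocompact $\Gamma$, since Parts 4 and 5 of Section 5 use unipotent elements. They also leave open the case of arithmetic groups with non-abelian unipotent radical.
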